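\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\SU}{\operatorname{SU}}

\title{Small-time control of states and flow maps\\ for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-8ex}

\begin{abstract}
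We consider the Schr\"odinger equation with a power nonlinearity on the torus $\T^d$, $d\ge2$, controlled through the amplitudes of finitely many potentials. Three potentials suffice in every dimension. We prove that the equation is globally approximately controllable in $H^s$, $s>d/2$, in arbitrarily small time. We then determine all maps which its controlled flow can approximate on compact sets of smooth normalized states: they are the continuous mass-preserving maps that commute with constant phases. In particular, one control steers any finite number of physically distinct smooth states close to independently chosen targets, which is impossible for the linear equation.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum system is usually steered by varying the strength of a few external fields. For a Bose--Einstein condensate, or for light in a Kerr medium, this leads to the bilinear control system
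\begin{equation}\label{eq:NLS}
 i\dot\psi=-\Delta\psi+V\psi+\kappa|\psi|^{2p}\psi+\sum_{j=1}^r u_j(t)W_j\psi .
\end{equation}
We study it on $\T^d=\R^d/2\pi\Z^d$. Here $p\ge1$ is an integer, $\kappa\in\R$, the potentials $V,W_j$ are smooth and real, and the controls $u_j$ are real and piecewise constant. The mass $\int|\psi|^2$ is conserved. The problem of \emph{global approximate controllability} asks whether every state can be brought arbitrarily close to every other state of the same mass. Its small-time version asks in addition that this take arbitrarily little time.

Duca and Nersesyan \cite{DN} showed that in small time one can change the phase of a solution of \eqref{eq:NLS} at will. Beauchard and Pozzoli \cite{BP} solved the small-time problem in $L^2$ for the linear equation, and Beauchard, Carles and Pozzoli \cite{BCP} did so for the logarithmic nonlinearity. These papers leave open the case of power nonlinearities, including the cubic one. The linear and logarithmic flows are Lipschitz in $L^2$, whereas \eqref{eq:NLS} in general has to be treated in a space such as $H^s$, $s>d/2$. In that topology the phases and diffeomorphisms used in \cite{BP,BCP} no longer have dense orbits, since they cannot create a vortex.

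In this paper we solve the problem in $H^s$ for all $d\ge2$. We use diffeomorphisms, acting on $\psi$ as on a half-density, to \emph{accelerate the terms of the equation one at a time}. A strong shear speeds up the dispersion and does not affect the nonlinearity. Once the dispersion can be cancelled, a strong compression speeds up the nonlinearity. Together they give control of the whole flow map.

\subsection*{Overview of the main results}

We assume throughout that $d\ge2$ and that the span of the $W_j$ contains either the three functions
\begin{equation}\label{eq:three}
 \sum_{j=1}^d j\cos x_j,\qquad \sum_{j=1}^d j\sin x_j,\qquad \cos(x_1+\dots+x_d),
\end{equation}
or the $2d$ functions used in \cite{DN,BP},
\begin{equation}\label{eq:standard}
 \cos x_j,\ \sin x_j\quad(j<d),\qquad \cos(x_1+\dots+x_d),\ \sin(x_1+\dots+x_d).
\end{equation}
For a control $u$ on a finite time interval, $\cR_u\psi$ is the final value of the solution starting at $\psi$. The existence of that solution is part of each statement below.

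\paragraph*{Control of states}
The first result holds for every power and for either sign of the nonlinearity.

\begin{theorem}[{\bf = Theorem \ref{thm:states}$'$}]\label{thm:A}
Let $s>d/2$, and let $\psi_0,\psi_1\in H^s$ have unit mass. For every $\varepsilon>0$ there is a control $u$ of duration less than $\varepsilon$ such that $\|\cR_u\psi_0-\psi_1\|_{H^s}<\varepsilon$.
\end{theorem}

Any other value of the mass reduces to this one by rescaling $\kappa$.

\paragraph*{Control of flow maps}
Suppose now that one control has to serve a whole family of initial states. Every map $\cR_u$ preserves the mass and commutes with constant phases. For $\kappa=0$ it also preserves all scalar products. For $\kappa\ne0$ the first two constraints are the only ones that survive approximation.

\begin{theorem}[{\bf = Theorem \ref{thm:maps}$'$}]\label{thm:B}
Let $\kappa\ne0$ and $s\ge0$. Let $K\subset C^\infty$ be a compact set of states of unit mass. Let $F\colon K\to H^s$ be a continuous map whose values have unit mass, and assume that $F(e^{i\theta}\psi)=e^{i\theta}F(\psi)$ whenever $\psi,e^{i\theta}\psi\in K$. For every $\varepsilon>0$ there is a control $u$ of duration less than $\varepsilon$ such that
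\[
 \sup_{\psi\in K}\|\cR_u\psi-F(\psi)\|_{H^s}<\varepsilon .
\]
\end{theorem}

For example, finitely many pairwise non-proportional smooth states of unit mass can be steered simultaneously close to arbitrary targets of unit mass. Note that $F$ need not be injective or symplectic.

\medskip
{\bf Notations} The torus carries the normalized measure. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, the latter being linear in the first argument. The set of smooth functions of unit mass is $\cS$. We put $e_k=e^{ik\cdot x}$, let $E_M$ be the span of the $e_k$ with $\max_j|k_j|\le M$, and let $P_M$ be the orthogonal projection onto $E_M$. The group $\SU(E_M)$ acts as the identity on $E_M^\perp$.

\medskip
{\bf Motivation} In an experiment the initial state is known only approximately. A linear evolution preserves this uncertainty, whatever the control. Theorem~\ref{thm:B} shows that a nonlinear one can remove it without any measurement. Indeed, if $\langle\psi,e\rangle\ne0$ on $K$ for some $e$, the theorem applies to $F(\psi)=\psi_1\langle\psi,e\rangle/|\langle\psi,e\rangle|$, which sends all of $K$ to the single physical state $\psi_1$.

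\medskip
{\bf Other approaches} Exact bilinear controllability is limited by the obstruction of Ball, Marsden and Slemrod \cite{BMS}; see \cite{CT} for the Gross--Pitaevskii equation. Local exact results in one dimension were obtained by Beauchard and Laurent \cite{BL}. For the linear equation in large time, approximate controllability was proved by Galerkin and averaging methods in \cite{CMSB}, and in higher Sobolev norms in \cite{Ne}. Morancey and Nersesyan \cite{MN} controlled several linear equations at once, between unitarily equivalent families.

The work closest to ours is \cite{DN,BP,BCP}. Section~\ref{sec:group} follows the scheme of \cite{DN} for phases and of \cite{BP} for diffeomorphisms, with all limits taken in Sobolev norms. The new steps are in Sections~\ref{sec:states} and~\ref{sec:maps}.

Several ingredients of Section~\ref{sec:maps} have finite-dimensional precedents. Nonlinear quantum evolutions can separate nearby states \cite{AL}, and a Kerr term together with quadratic Hamiltonians is universal for finitely many quantum oscillators \cite{LB}. We read the intensity of an auxiliary mode through a cross-Kerr coupling, as in nondemolition measurements \cite{IHY}. We then use the polynomial approximation argument of ensemble control, due to Li and Khaneja \cite{LK}; see also \cite{AS}.

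\medskip
{\bf Organization of the paper} Section~\ref{sec:group} shows that phases and diffeomorphisms can be applied in no time. Section~\ref{sec:states} does the same for linear isometries and proves Theorem~\ref{thm:A}. Section~\ref{sec:maps} treats nonlinear maps and proves Theorem~\ref{thm:B}. Section~\ref{sec:further} lists what is not covered, and Appendix~\ref{app} contains the averaging lemma used throughout.

\section{Phases and diffeomorphisms}\label{sec:group}

\subsection{Reachable maps}

In this section $\cX$ is either $H^s$, $s>d/2$, or the Fr\'echet space $C^\infty$. By the standard local theory (see, e.g., \cite{Tao}), equation \eqref{eq:NLS} is locally well posed in $H^s$, and a solution keeps its regularity for as long as it stays bounded. Hence every $\cR_u$ is a continuous map defined on an open subset of $\cX$. We abbreviate $N(\psi)=-i(V+\kappa|\psi|^{2p})\psi$.

\begin{definition}
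A continuous map $F\colon K\to\cX$ on a compact set $K\subset\cX$ is \emph{reachable in time} $T\ge0$ if it is a uniform limit on $K$ of maps $\cR_{u_n}$ whose durations $T_n$ satisfy $\limsup T_n\le T$. It is \emph{instantaneous} if one can take $T=0$. For a map on a larger set, these terms refer to all its restrictions to compact subsets.
\end{definition}

The next lemma will be used without further mention.

\begin{lemma}
{\rm(a)} If $F$ is reachable on $K$ in time $T$, and $F'$ is reachable on $F(K)$ in time $T'$, then $F'\circ F$ is reachable in time $T+T'$.

{\rm(b)} A uniform limit of maps reachable in times $T_n$, with $\limsup T_n\le T$, is reachable in time $T$.
\end{lemma}

\begin{proof}
For (a), first fix $u'$ with $\cR_{u'}$ close to $F'$ on $F(K)$. This map is continuous on a neighborhood of the compact set $F(K)$. So if $\cR_{u_n}\to F$ uniformly, then $\cR_{u'}\circ\cR_{u_n}\to\cR_{u'}\circ F$ uniformly. Part (b) is a diagonal argument.
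\end{proof}

\subsection{The action on half-densities}

A diffeomorphism $\phi$ isotopic to the identity acts by the unitary operator
\[
 U_\phi\psi=\sqrt{\operatorname{Jac}\phi}\;\psi\circ\phi .
\]
This action is jointly continuous on $\cX$. The flow of a vector field $X$ acts by $e^{t\cL_X}$, where $\cL_X=X\cdot\nabla+\frac12\operatorname{div}X$.

\begin{lemma}\label{lem:fast}
Let $X_n\to X$ and $h_n\to h$ be real vector fields and functions converging in $C^\infty$, and let $\varepsilon_n\to0$. Then the time-$t$ maps of
\[
 \dot\psi=\cL_{X_n}\psi+ih_n\psi+\varepsilon_n\big(i\Delta\psi+N(\psi)\big)
\]
converge to $e^{t(\cL_X+ih)}$ uniformly on compact subsets of $\cX$.
\end{lemma}

\begin{proof}
The operator $A_n=\cL_{X_n}+ih_n+i\varepsilon_n\Delta$ is skew-adjoint. Its commutator with $(1-\Delta)^{s/2}$ is bounded from $H^s$ to $L^2$, uniformly in $n$. Thus $\|e^{tA_n}\|_{H^s\to H^s}\le e^{C_s|t|}$ for every $s\ge0$. Moreover $A_n\to\cL_X+ih$ in norm from $H^{s+2}$ to $H^s$. By Duhamel's formula and density, the groups converge strongly on $H^s$, hence uniformly on compact sets. Since $H^s$ is an algebra, the term $\varepsilon_nN$ changes the solution by $O(\varepsilon_n)$ on bounded sets. For $\cX=C^\infty$ apply this with every $s$.
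\end{proof}

\begin{definition}
Let $\mathcal C$ be the set of real $h\in\cX$ such that multiplication by $e^{ith}$ is instantaneous for all $t\ge0$, and put $\cH=\mathcal C\cap(-\mathcal C)$. Let $\mathfrak g$ be the set of smooth vector fields $X$ such that $e^{t\cL_X}$ is instantaneous for all $t\in\R$.
\end{definition}

The set $\mathcal C$ is a closed convex cone, so $\cH$ is a closed subspace. It contains each $W_j$: apply a constant control of size $1/\varepsilon$ during a time $t\varepsilon$ and use Lemma~\ref{lem:fast}. The product formulas for the flows of a sum and of a commutator of vector fields converge in $C^\infty$, so $\mathfrak g$ is a closed Lie algebra. Finally, $U_\phi e^{ih}U_\phi^{-1}=e^{ih\circ\phi}$. Differentiating along a flow, we get
\begin{equation}\label{eq:module}
 X\cdot\nabla h\in\cH\qquad\text{for }X\in\mathfrak g\text{ and smooth }h\in\cH .
\end{equation}

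\begin{lemma}\label{lem:potential}
Let $h\colon[0,T]\to\cH$ be continuous. The time-$T$ map of
\begin{equation}\label{eq:potential}
 \dot\psi=i\Delta\psi+N(\psi)+ih(t)\psi
\end{equation}
is reachable in time $T$ on every compact set on which it is defined.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into $n$ equal intervals. On the first half of each solve $\dot\psi=2(i\Delta\psi+N(\psi))$, and on the second half solve $\dot\psi=2ih(t)\psi$. The former is the uncontrolled evolution for the time $T/n$, and the latter is instantaneous. So the resulting map is reachable in time $T$.

Let $\sigma_n(t)$ be twice the time spent in first halves up to $t$. Then $\sigma_n(t)\to t$ uniformly, and the indicator function of the first halves tends weakly to $1/2$. Hence Lemma~\ref{lem:averaging} applies in $H^s$ to the equation for $e^{-i\sigma_n(t)\Delta}\psi$. Its limit is \eqref{eq:potential}, written for $e^{-it\Delta}\psi$.
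\end{proof}

\begin{lemma}[cf.\ \cite{DN,BP}]\label{lem:gradient}
Let $\varphi\in\cH$ be smooth. Then $-|\nabla\varphi|^2\in\mathcal C$. If moreover $|\nabla\varphi|^2\in\cH$, then $\nabla\varphi\in\mathfrak g$.
\end{lemma}

\begin{proof}
The substitution $\psi=e^{i\lambda\varphi}\eta$ and its inverse are instantaneous. They turn \eqref{eq:potential} into
\[
 \dot\eta=i\Delta\eta+N(\eta)-2\lambda\cL_{\nabla\varphi}\eta+i\big(h-\lambda^2|\nabla\varphi|^2\big)\eta .
\]
Take $h=0$, evolve for the time $t/\lambda^2$, and let $\lambda\to\infty$. By Lemma~\ref{lem:fast} the limit is $e^{-it|\nabla\varphi|^2}$. For the second claim take $h=\lambda^2|\nabla\varphi|^2$, evolve for the time $t/(2|\lambda|)$, and let $\lambda\to\pm\infty$. The limit is $e^{\mp t\cL_{\nabla\varphi}}$.
\end{proof}

\subsection{Saturation}

\begin{proposition}\label{prop:group}
The space $\cH$ contains all real functions in $\cX$. The operator $U_\phi$ is instantaneous for every diffeomorphism $\phi$ isotopic to the identity.
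\end{proposition}

\begin{proof}
Suppose that $\varphi_1,\varphi_2\in\cH$ are smooth and that $|\nabla\varphi_1|^2+|\nabla\varphi_2|^2$ is a constant $c>0$. Then $-c\in\mathcal C$. As $e^{-itc}$ is periodic in $t$, all constants lie in $\cH$. Hence $|\nabla\varphi_1|^2=c-|\nabla\varphi_2|^2\in\mathcal C$, and Lemma~\ref{lem:gradient} gives $\nabla\varphi_1\in\mathfrak g$. Likewise $\nabla\varphi_2\in\mathfrak g$.

Let $\Lambda=\{k\in\Z^d: e_k\in\cH\otimes\C\}$, a symmetric set. Apply the observation above to $\cos(l\cdot x)$ and $\sin(l\cdot x)$, and use \eqref{eq:module}. This yields
\begin{equation}\label{eq:rule}
 k,l\in\Lambda,\quad k\cdot l\ne0\quad\Longrightarrow\quad k+l\in\Lambda .
\end{equation}

We claim that $\Lambda$ contains $\mathbf 1=(1,\dots,1)$ and all basis vectors. For the family \eqref{eq:standard}, subtract the first $d-1$ basis vectors from $\mathbf 1$ by \eqref{eq:rule}. For the family \eqref{eq:three}, denote its members by $\varphi_1,\varphi_2,\varphi_3$. The observation applies to the first two, so
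\[
 Z=[\nabla\varphi_1,\nabla\varphi_2]=\sum_j j^2\partial_j\in\mathfrak g .
\]
The summands of $\varphi_1+i\varphi_2=\sum_j je^{ix_j}$ are eigenfunctions of $Z$ with distinct eigenvalues. By \eqref{eq:module} each of them lies in $\cH\otimes\C$. Also $Z\varphi_3$ is a nonzero multiple of $\sin(\mathbf 1\cdot x)$. This proves the claim.

By \eqref{eq:rule}, $\Lambda$ contains all multiples of the basis vectors. Changing the coordinates of $\mathbf 1$ one at a time, we get $\Lambda=\Z^d$. This proves the first statement. Lemma~\ref{lem:gradient} now shows that $\mathfrak g$ contains all gradients. For $m=k+l$ we have
\[
 [e_k\,k\cdot\nabla,\ e_l\,l\cdot\nabla]=i(k\cdot l)\,e_m\,(m-2k)\cdot\nabla .
\]
So $e_m\,k\cdot\nabla\in\mathfrak g\otimes\C$ whenever $k\cdot(m-k)\ne0$. Taking for $k$ large multiples of the basis vectors, we see that $\mathfrak g$ contains all smooth vector fields. Finally, the end point of an isotopy is a $C^\infty$ limit of products of autonomous flows.
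\end{proof}

\section{Control of states}\label{sec:states}

From now on $\cX=C^\infty$, except in Section~\ref{sec:smoothing}. Let $\Psi_t$ be the local flow of $\dot\psi=i\Delta\psi-i\kappa|\psi|^{2p}\psi$. By Lemma~\ref{lem:potential} with $h=V$, it is reachable in time $t$.

\subsection{Shears and acc\-el\-erated dispersion}

\begin{proposition}\label{prop:dispersion}
The operators $e^{it\partial_j^2}$ are instantaneous for all $j$ and all $t\in\R$.
\end{proposition}

\begin{proof}
We may take $j=1$ and, by periodicity in $t$, also $t>0$. Let $b$ be a smooth real function on the circle and let $\lambda\ge1$. Conjugate $\Psi_{t/\lambda^2}$ by the volume-preserving shear
\[
 \psi(x)=\eta\big(x_1+\lambda b(x_2),x_2,\dots,x_d\big).
\]
The result is reachable in time $t/\lambda^2$. It is the time-$t$ map of
\begin{equation}\label{eq:shear}
 \dot\eta=A\eta-i\lambda^{-2}\kappa|\eta|^{2p}\eta,\qquad
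 A=iD^2+i\lambda^{-2}\sum_{j\ne2}\partial_j^2,\qquad
 D=b'(x_2)\partial_1+\lambda^{-1}\partial_2 .
\end{equation}
We need bounds that are uniform in $\lambda$. Give the weight $2$ to $\partial_2$, and the weight $1$ to $D$ and to the other $\partial_j$. Put
\[
 |\eta|_m^2=\sum_w\|w\eta\|^2,
\]
where $w$ runs over all words of weight at most $m$ in these vector fields, the empty word included. With constants independent of $\lambda$,
\[
 \|\eta\|_{H^{\lfloor m/2\rfloor}}\le C|\eta|_m\le C'\|\eta\|_{H^m}.
\]
For $m\ge4d$ we also have $|\eta\eta'|_m\le C|\eta|_m|\eta'|_m$. Indeed, in each term of the Leibniz formula one factor carries a word of weight at most $m/2$. Its supremum is bounded by its $H^d$ norm, which costs an additional weight of at most $2d$.

The only letter that does not commute with $A$ is $\partial_2$, and
\[
 [\partial_2,A]=i\big(2b''\partial_1D+\lambda^{-1}b'''\partial_1\big)
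\]
has weight at most $2$. So for a word $w$ of weight at most $m$, the commutator $[w,A]$ is a combination of such words with uniformly bounded coefficients. As $A$ is skew-symmetric,
\[
 \frac{d}{dt}|\eta|_m^2\le C_m|\eta|_m^2+C_m\lambda^{-2}|\eta|_m^{2p+2}.
\]
Fix a compact set of initial data. For each $m$ and all large $\lambda$, the solutions therefore exist on $[0,t]$ and are uniformly bounded in $H^{\lfloor m/2\rfloor}$.

Equation \eqref{eq:shear} now reads $\dot\eta=ib'(x_2)^2\partial_1^2\eta+O(\lambda^{-1})$ in $L^2$. The operator $\exp(itb'^2\partial_1^2)$ multiplies the $k$-th Fourier coefficient in $x_1$ by $\exp(-itk^2b'(x_2)^2)$. It is unitary, and it is continuous on $C^\infty$. So our maps converge to it in $L^2$ and, by interpolation, in every Sobolev norm. Thus $\exp(itb'^2\partial_1^2)$ is instantaneous. The product of these operators for $b=\sin$ and $b=\cos$ is $e^{it\partial_1^2}$.
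\end{proof}

\subsection{Linear isometries}

Instantaneous flows can be averaged.

\begin{lemma}\label{lem:mix}
Let $\mu$ be a probability measure on a compact metric space $\Theta$. Let $f_\theta$, $\theta\in\Theta$, be vector fields on $C^\infty$ whose forward flows exist globally and are instantaneous. Assume that for each $s>d/2$ they extend to $H^s$, are bounded and Lipschitz on bounded sets uniformly in $\theta$, and are continuous in $\theta$ at each point. Then the forward flow of $\int f_\theta\,d\mu$ is instantaneous on every compact set on which it exists in $C^\infty$.
\end{lemma}

\begin{proof}
Choose step functions $\theta_n(t)$ such that $dt\otimes\delta_{\theta_n(t)}\to dt\otimes\mu$ weakly. The flow of $f_{\theta_n(t)}$ is a finite product of instantaneous maps. Apply Lemma~\ref{lem:averaging} in every $H^s$.
\end{proof}

\begin{proposition}\label{prop:SU}
Every element of $\SU(E_M)$, $M\ge1$, is instantaneous.
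\end{proposition}

\begin{proof}
For $\theta\in\T^d$ put $\Gamma_\theta=\exp(i\sum_j\theta_j\partial_j^2)$. These operators are instantaneous and are isometries of every $H^s$. Let $k$ and $l=k+m$ differ in every coordinate. We have
\[
 \Gamma_\theta^{-1}\big(e_m\,\Gamma_\theta e_n\big)=\chi_n(\theta)\,e_{n+m},\qquad
 \chi_n(\theta)=\exp\Big(i\sum_j\theta_j(2m_jn_j+m_j^2)\Big).
\]
Since all $m_j\ne0$, the characters $\chi_n$, $n\in\Z^d$, are distinct. For $c\in\C$ put $h_\theta=2\operatorname{Re}\big(c\,\overline{\chi_k(\theta)}\,e_m\big)$. The flow of $i\Gamma_\theta^{-1}h_\theta\Gamma_\theta$ is instantaneous, and orthogonality of characters gives
\[
 \int_{\T^d}i\Gamma_\theta^{-1}h_\theta\Gamma_\theta\,d\theta
 =ic\,\langle\cdot,e_k\rangle e_l+i\bar c\,\langle\cdot,e_l\rangle e_k .
\]
By Lemma~\ref{lem:mix} the flows of these operators are instantaneous. They generate the group $\SU(2)$ of the plane spanned by $e_k$ and $e_l$. For any two frequencies of $E_M$ there is a third one that differs from both in every coordinate. Hence these subgroups generate $\SU(E_M)$.
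\end{proof}

\begin{definition}
A \emph{regular isometry} is a linear map $J\colon C^\infty\to C^\infty$ that preserves the $L^2$ norm and is bounded on every $H^s$, $s\ge0$. It need not be surjective.
\end{definition}

\begin{proposition}\label{prop:isometry}
Let $J$ be a regular isometry and $K\subset C^\infty$ a compact set. Then $J$ is instantaneous on $K$, and $J^{-1}$ is instantaneous on $J(K)$.
\end{proposition}

\begin{proof}
Write $O(M^{-\infty})$ for a quantity that decays faster than every power of $M$. For every $s$,
\[
 \|(1-P_{M^2})JP_M\|_{L^2\to L^2}\le C_sM^{-2s}M^s .
\]
Hence the map $Q=P_{M^2}J\colon E_M\to E_{M^2}$ satisfies $Q^*Q=1+O(M^{-\infty})$. For large $M$, extend the isometry $Q(Q^*Q)^{-1/2}$ to an element $J_M\in\SU(E_{M^2})$. Since $\|(1-P_M)\psi\|=O(M^{-\infty})$ uniformly on $K$, we get
\[
 \|J_M\psi-J\psi\|=\|\psi-J_M^{-1}J\psi\|=O(M^{-\infty}).
\]
So the components in $E_{M^2}$ of both differences tend to zero in every $H^s$. Their components in $E_{M^2}^\perp$ both equal $(1-P_{M^2})(\psi-J\psi)$, which tends to zero in $C^\infty$ uniformly on $K$.
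\end{proof}

\subsection{Smoothing of a state}\label{sec:smoothing}

The limits above lose derivatives, so a state in $H^s$ must first be made smooth. We use the observability theorem of Jaffard \cite{Ja} and Komornik \cite{Ko}; see also \cite{AM}. It states that for every nonempty open $\Omega\subset\T^d$ and every $T>0$ there is a constant $C$ with
\begin{equation}\label{eq:observability}
 \|\zeta\|^2\le C\int_0^T\!\!\int_\Omega|e^{it\Delta}\zeta|^2\qquad\text{for all }\zeta\in L^2 .
\end{equation}

\begin{lemma}\label{lem:smoothing}
Let $s>d/2$ and $0\ne\psi_0\in H^s$. For every small $T>0$ there is a real $h\in C([0,T],H^s)$ such that the solution of $\dot\psi=i\Delta\psi+ih\psi$, $\psi(0)=\psi_0$, is a trigonometric polynomial at time $T$.
\end{lemma}

\begin{proof}
The function $\psi_*=e^{it\Delta}\psi_0$ is continuous in $(t,x)$. For small $T$ we can thus choose a smooth real $\chi(x)\not\equiv0$ such that $\psi_*$ has no zero on $[0,T]\times\operatorname{supp}\chi$. Composition with smooth functions is continuous on $H^s$, so $\chi^2/\psi_*\in C([0,T],H^s)$. For $\zeta\in H^s$ let $\psi_\zeta$ be the solution with the potential
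\[
 h_\zeta=2\operatorname{Im}\big(\chi^2\,e^{it\Delta}\zeta/\psi_*\big).
\]
Then $\Phi(\zeta)=e^{-iT\Delta}\psi_\zeta(T)$ is a smooth map of the real Hilbert space $H^s$ to itself. We have $\Phi(0)=\psi_0$ and $d\Phi(0)=G-R$, where
\[
 G\zeta=\int_0^Te^{-it\Delta}\big(\chi^2e^{it\Delta}\zeta\big)\,dt,\qquad
 R\zeta=\int_0^Te^{-it\Delta}\big(\nu\,\overline{e^{it\Delta}\zeta}\,\big)\,dt,\qquad
 \nu=\chi^2\psi_*/\overline{\psi_*}.
\]

The operator $G$ is invertible on $L^2$ by \eqref{eq:observability}. Conjugating it by the translation by $y$ amounts to translating $\chi$, so the conjugate is a smooth function of $y$ in operator norm. The same then holds for $G^{-1}$. Therefore $G^{-1}$ is bounded on $H^n$ for all integers $n\ge0$, and on $H^s$ by interpolation.

The operator $R$ is compact on $H^s$. Its norm is at most $C\|\nu\|_{L^1H^s}$, so it suffices to check this for $\nu=\mathbf 1_{[t_1,t_2]}(t)\,e_n$. In that case $R$ is antilinear and sends $e_k$ to $e_{n-k}\int_{t_1}^{t_2}e^{it(|k|^2+|n-k|^2)}dt$. This coefficient tends to zero as $k\to\infty$.

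Thus $d\Phi(0)$ has closed range of finite codimension. By density of trigonometric polynomials, this range and some $E_M$ together span $H^s$. So the map $(\zeta,v)\mapsto\Phi(\zeta)+v$ on $H^s\times E_M$ is a submersion at the origin. Its image contains a neighborhood of $\psi_0$, and hence a trigonometric polynomial. For the corresponding $\zeta$, both $\Phi(\zeta)$ and $\psi_\zeta(T)$ are trigonometric polynomials.
\end{proof}

\begin{theorem}\label{thm:states}
Let $\cX=H^s$, $s>d/2$. For any $\psi_0,\psi_1\in H^s$ of unit mass, the map $\psi_0\mapsto\psi_1$ is instantaneous.
\end{theorem}

\begin{proof}
The solution $\psi$ of Lemma~\ref{lem:smoothing} also solves \eqref{eq:potential} with the potential $h+V+\kappa|\psi|^{2p}$, which lies in $C([0,T],H^s)$. By Proposition~\ref{prop:group} and Lemma~\ref{lem:potential}, the trigonometric polynomial $\psi(T)$ is reachable from $\psi_0$ in time $T$. By Proposition~\ref{prop:SU} it can be sent instantaneously to any trigonometric polynomial of unit mass, in $C^\infty$ and hence in $H^s$. These polynomials approximate $\psi_1$, and $T$ is arbitrarily small.
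\end{proof}

\section{Control of flow maps}\label{sec:maps}

In this section $\kappa\ne0$ and $q=p+1$.

\subsection{Compressions and accelerated nonlinearity}

\begin{proposition}\label{prop:Kerr}
Let $a\ge0$ be a smooth function that vanishes on a nonempty open set. Then the map
\[
 \mathcal K_a(\psi)=\exp\big(-i\kappa a|\psi|^{2p}\big)\psi
\]
is instantaneous.
\end{proposition}

\begin{proof}
We use the same notation $\mathcal K_a$ for any smooth $a$, and first take a constant $a=t>0$. By Proposition~\ref{prop:dispersion}, the map $(e^{-it\Delta/n}\Psi_{t/n})^n$ is reachable in time $t$. It is the time-$t$ map of
\[
 \dot\eta=-i\kappa\,e^{-i\sigma\Delta}\big(|e^{i\sigma\Delta}\eta|^{2p}e^{i\sigma\Delta}\eta\big),
\]
where $\sigma\in[0,t/n)$ is the time since the last multiple of $t/n$. By Lemma~\ref{lem:averaging} it converges to $\mathcal K_t$. So $\mathcal K_t$ is reachable in time $t$.

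Since $\psi$ transforms as a half-density,
\[
 U_\phi\,\mathcal K_t\,U_\phi^{-1}=\mathcal K_{t(\operatorname{Jac}\phi)^{-p}} .
\]
By Moser's theorem \cite{Mo}, every smooth positive function of mean one is the Jacobian of a diffeomorphism isotopic to the identity. For $\delta>0$ choose
\[
 \operatorname{Jac}\phi=c_\delta\,(a+\delta)^{-1/p},\qquad c_\delta^{-1}=\int(a+\delta)^{-1/p},\qquad t=c_\delta^{\,p}.
\]
Then $\mathcal K_{a+\delta}$ is reachable in time $c_\delta^{\,p}$. This time tends to zero with $\delta$, because $a$ vanishes on an open set.
\end{proof}

\subsection{Polynomial Hamiltonians}

Let $\mathcal P_M$ be the space of real-valued polynomials on $E_M$ that are homogeneous of degree $q$ in $\psi$ and of degree $q$ in $\bar\psi$. The \emph{flow} of $H\in\mathcal P_M$ is that of $\dot\psi=-i\,\partial H/\partial\bar\psi$ on $E_M$, extended by the identity on $E_M^\perp$. It preserves the mass, so it exists globally and preserves $\cS$.

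\begin{lemma}\label{lem:one-mode}
For every $e\in E_M$ the forward flow of $\kappa|\langle\psi,e\rangle|^{2q}$ is instantaneous.
\end{lemma}

\begin{proof}
We may assume $\|e\|=1$. The idea is to separate the mode $e$ from all the others in space. Choose a smooth real function $\omega$ on the circle that vanishes on an interval $I$ and satisfies $\omega(x)^2+\omega(x+\pi)^2=2$; such windows are familiar from local Fourier bases \cite{CM}. Then
\[
 J_0\psi(x)=\omega(x_1)\,\psi(2x_1,x_2,\dots,x_d)
\]
is a regular isometry whose values vanish on the strip $x_1\in I$. Choose smooth functions $g$ and $a\ge0$ supported in this strip, with $\|g\|=1$ and $\int a|g|^{2q}=1$. Put
\[
 J\psi=J_0(\psi-ze)+zg,\qquad z=\langle\psi,e\rangle,\qquad \Sigma=1-2\langle\cdot,g\rangle g .
\]
Both $J$ and the reflection $\Sigma$ are regular isometries.

Let $f(\eta)=-i\kappa a|\eta|^{2p}\eta$. By Propositions~\ref{prop:Kerr} and~\ref{prop:isometry}, Lemma~\ref{lem:mix} applies to the two fields $f$ and $\Sigma f\Sigma$. At $\eta=J\psi$ we have $f(\eta)=-i\kappa|z|^{2p}z\,a|g|^{2p}g$ and $f(\Sigma\eta)=-f(\eta)$. So the average of the two fields there is
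\[
 \tfrac12(1-\Sigma)f(\eta)=\langle f(\eta),g\rangle g=-i\kappa|z|^{2p}z\,g .
\]
Its flow preserves the range of $J$, fixes $J_0(\psi-ze)$, and moves $z$ by $\dot z=-i\kappa|z|^{2p}z$. Conjugating by $J$, we obtain the required flow with time rescaled by $q$.
\end{proof}

This gives only the sign of the nonlinearity that is present in the equation. On $\cS$ the sign can be reversed.

\begin{proposition}\label{prop:polynomial}
The flow of every $H\in\mathcal P_M$ is instantaneous on $\cS$.
\end{proposition}

\begin{proof}
Let $\mathcal Q_M\subset\mathcal P_M$ consist of those $H$ whose forward flow is instantaneous on $\cS$. It is a closed convex cone, by the product formula for flows on the unit ball of $E_M$. By Lemma~\ref{lem:one-mode} it contains $\kappa|\langle\psi,e\rangle|^{2q}$ for all $e\in E_M$. These polynomials span $\mathcal P_M$, since a Hermitian form on $\operatorname{Sym}^qE_M$ that vanishes on all $e^{\otimes q}$ is zero. It therefore suffices to show that $-\kappa|\langle\psi,e\rangle|^{2q}\in\mathcal Q_M$ for $\|e\|=1$.

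A standard complex Gaussian variable has the moments $\mathbb E|\xi|^{2j}=j!$. The functions $1,|\xi|^2,\dots,|\xi|^{2q}$ are linearly independent on the unit disc. So a small change of the Gaussian density on this disc yields a random variable $\xi$ and a number $c>0$ with
\[
 \mathbb E|\xi|^{2j}=j!\quad(0\le j<q),\qquad \mathbb E|\xi|^{2q}=q!-c .
\]
For $L\ge M$ let $\gamma$ be an independent standard Gaussian vector in $E_L\cap e^\perp$. The expectation of $|\langle\psi,\xi e+\gamma\rangle|^{2q}$ over $\gamma$ is a polynomial in $|\xi|^2$ of degree at most $q$, and its coefficient of $|\xi|^{2q}$ is $|\langle\psi,e\rangle|^{2q}$. For a Gaussian $\xi$ the full expectation would be $q!\,\|P_L\psi\|^{2q}$. Hence
\[
 \kappa\,\mathbb E|\langle\psi,\xi e+\gamma\rangle|^{2q}
 =\kappa\,q!\,\|P_L\psi\|^{2q}-\kappa c\,|\langle\psi,e\rangle|^{2q} .
\]
The left side lies in $\mathcal Q_L$, and $c$ does not depend on $L$.

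The flows of the two terms on the right commute. The first one multiplies $P_L\psi$ by $\exp(-it\kappa q\,q!\,\|P_L\psi\|^{2p})$. As $L\to\infty$, this converges uniformly on compact subsets of $\cS$ to multiplication by a constant phase, which can be undone instantaneously. So the forward flow of the second term is instantaneous on $\cS$.
\end{proof}

\subsection{State-dependent unitary transformations}

\begin{theorem}\label{thm:maps}
Let $K\subset\cS$ be compact. A continuous map $F\colon K\to C^\infty$ is instantaneous if and only if it takes values in $\cS$ and satisfies $F(e^{i\theta}\psi)=e^{i\theta}F(\psi)$ whenever $\psi,e^{i\theta}\psi\in K$.
\end{theorem}

Theorem~\ref{thm:B} follows by applying this to $P_MF/\|P_MF\|$ with $M$ large. The proof approximates $F$ by a unitary matrix that depends on the state. The information needed to choose this matrix is stored in the intensities of a few modes of very small amplitude.

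\begin{proof}
The conditions are necessary because every $\cR_u$ satisfies them. For the converse, extend $F$ equivariantly to the union of the phase orbits of $K$. The extension is well defined, and it is continuous by compactness. So we may assume that $K$ is invariant under phases.

\smallskip
\emph{Step 1: reduction to a matrix function.}
Take $M$ so large that $P=P_M$ vanishes nowhere on $K\cup F(K)$. Define a regular isometry by $Je_k=e_k$ for $e_k\in E_M$ and $Je_k=e_{2k}$ otherwise. Its norm on $H^s$ is at most $2^s$. Therefore the maps
\[
 F_M(\psi)=\frac{\|P\psi\|}{\|PF(\psi)\|}\,PF(\psi)+J(1-P)\psi
\]
converge to $F$ in $C^\infty$, uniformly on $K$. It suffices to show that each $F_M$ is instantaneous.

Infinitely many $e_k$ are orthogonal to the range of $J$; call them \emph{free}. Let $\iota$ be a unitary map of $E_M$ onto a span of free modes, and put $\cE=E_M\oplus\iota E_M$. For $\psi\in K$ define
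\[
 \alpha=\frac{P\psi}{\|P\psi\|},\qquad
 \beta=\frac{\iota PF(\psi)}{\|PF(\psi)\|},\qquad
 B(\psi)=\frac\pi2\big(\langle\cdot,\alpha\rangle\beta-\langle\cdot,\beta\rangle\alpha\big).
\]
The vectors $\alpha,\beta$ are orthonormal, so $B(\psi)\in\mathfrak{su}(\cE)$ and $e^{B(\psi)}\alpha=\beta$. The function $B$ is continuous. Since $F$ is equivariant, $B$ is constant on phase orbits. Fix $U_0\in\SU(\cE)$ with $U_0\iota=\mathrm{id}$. Then
\begin{equation}\label{eq:FM}
 F_M(\psi)=U_0e^{B(\psi)}P\psi+J(1-P)\psi .
\end{equation}

\smallskip
\emph{Step 2: factorization.}
The functions $|\langle\psi,v\rangle|^{2p}$, with $v$ a trigonometric polynomial, separate the phase orbits in $K$. By the Stone--Weierstrass theorem, $B$ can be uniformly approximated by $\tilde B(y(\psi))$, where $\tilde B$ is an $\mathfrak{su}(\cE)$-valued polynomial and
\[
 y_j(\psi)=|\langle\psi,v_j\rangle|^{2p},\qquad j=1,\dots,m,
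\]
for some trigonometric polynomials $v_j$.

Consider the finite products $U(y)$ of factors $e^{C}$ and $e^{y_jC}$ with $C\in\mathfrak{su}(\cE)$. Consider next the polynomials $\tilde B$ such that every $e^{t\tilde B}$, $t\in\R$, is a uniform limit of such products on $y(K)$. By the product and commutator formulas for matrix exponentials, they form a Lie algebra. It contains all $C$ and $y_jC$. As $\mathfrak{su}(\cE)$ is spanned by commutators, it contains all $\mathfrak{su}(\cE)$-valued polynomials, by induction on the degree. In view of \eqref{eq:FM}, it remains to show that for each product $U(y)$ the map
\begin{equation}\label{eq:target}
 \psi\mapsto U(y(\psi))P\psi+J(1-P)\psi
\end{equation}
is instantaneous on $K$.

\smallskip
\emph{Step 3: realization.}
Choose distinct free modes $w_1,\dots,w_m$ outside $\cE$, and put $Y=\sum_j\langle\cdot,v_j\rangle v_j$. For small $\delta>0$,
\[
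 J_\delta\psi=J(1-\delta^2Y)^{1/2}\psi+\delta\sum_j\langle\psi,v_j\rangle w_j
\]
is a regular isometry, hence instantaneous. The state $\eta=J_\delta\psi\in\cS$ satisfies
\begin{equation}\label{eq:stored}
 \delta^{-2p}|\langle\eta,w_j\rangle|^{2p}=y_j(\psi),\qquad j=1,\dots,m .
\end{equation}
For $C\in\mathfrak{su}(\cE)$, extended by zero on $\cE^\perp$, consider
\[
 H(\eta)=\delta^{-2p}\,|\langle\eta,w_j\rangle|^{2p}\,\langle iC\eta,\eta\rangle .
\]
It belongs to $\mathcal P_L$ for large $L$, so its flow is instantaneous by Proposition~\ref{prop:polynomial}. This flow changes only the component of $\eta$ in $\cE$ and the phase of $\langle\eta,w_j\rangle$. In particular it preserves all the relations \eqref{eq:stored}. Its time-one map therefore acts on the component in $\cE$ by $e^{y_j(\psi)C}$. The constant factors $e^C$ are instantaneous by Proposition~\ref{prop:SU}.

Apply $J_\delta$ and then these maps, one for each factor of $U$. The composition is instantaneous. It applies $U(y(\psi))$ to the component of $J_\delta\psi$ in $\cE$, changes the phases of the $m$ coefficients along the $w_j$, and does nothing else. Those coefficients are $O(\delta)$. So the result differs from \eqref{eq:target} by $O(\delta)$, uniformly on $K$, and the difference lies in a fixed finite-dimensional space of trigonometric polynomials. Letting $\delta\to0$ completes the proof.
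\end{proof}

\begin{remark}
Each $\cR_u$ is injective and symplectic, while the limit $F$ need not be. The lost information is carried by the modes $w_j$. Their amplitudes tend to zero, but their phases oscillate faster and faster as functions of $\psi$.
\end{remark}

\section{Further directions}\label{sec:further}

The following cases are not covered by our proofs.

\begin{enumerate}
\item The shear in Proposition~\ref{prop:dispersion} needs two dimensions, and this is the only place where $d\ge2$ is used. Does that proposition hold on the circle?

\item Theorem~\ref{thm:B} concerns smooth initial states, because Lemma~\ref{lem:smoothing} regularizes only one state at a time. Does it hold for compact subsets of $H^s$?

\item We used a fixed mass to reverse the sign of the nonlinearity in Proposition~\ref{prop:polynomial}. Does Theorem~\ref{thm:B} extend to families of varying mass?

\item On a general closed manifold one needs a substitute for the commuting operators $\Gamma_\theta$. On the torus, one may ask for the least number of potentials for which Theorem~\ref{thm:A} holds.
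\end{enumerate}

\appendix
\section{Averaging in Banach spaces}\label{app}

We recall a form of the classical Bogolyubov averaging principle that is uniform on compact sets.

\begin{lemma}\label{lem:averaging}
Let $\mathcal B$ be a Banach space and $f_n,f\colon[0,T]\times\mathcal B\to\mathcal B$. Assume that these maps are piecewise continuous in $t$, and that they are bounded and Lipschitz in $y$ on bounded sets, uniformly in $n$ and $t$. Assume also that
\[
 \int_0^tf_n(\tau,y)\,d\tau\to\int_0^tf(\tau,y)\,d\tau\qquad\text{for all }t\in[0,T],\ y\in\mathcal B .
\]
Let $K$ be a compact set of initial data for which the solutions of $\dot y=f(t,y)$ exist on $[0,T]$. Then for large $n$ the solutions of $\dot y_n=f_n(t,y_n)$ with the same data exist on $[0,T]$, and $y_n\to y$ uniformly on $[0,T]\times K$.
\end{lemma}

\begin{proof}
The trajectories $y$ form a compact subset of $C([0,T],\mathcal B)$. Put
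\[
 \varepsilon_n=\sup_{y,t}\Big\|\int_0^t(f_n-f)(\tau,y(\tau))\,d\tau\Big\|_{\mathcal B}.
\]
If $y$ is replaced by a fixed step function, the integral tends to zero by assumption. The convergence is uniform in $t$, since the integrands are uniformly bounded. All trajectories can be approximated uniformly, to any given accuracy, by finitely many step functions. So the Lipschitz bound gives $\varepsilon_n\to0$.

Let $\ell$ be a common Lipschitz constant on the unit neighborhood of the trajectories. As long as $\|y_n-y\|_{\mathcal B}\le1$,
\[
 \|y_n(t)-y(t)\|_{\mathcal B}\le\varepsilon_n+\ell\int_0^t\|y_n-y\|_{\mathcal B}\,d\tau .
\]
Gronwall's inequality gives $\|y_n-y\|_{\mathcal B}\le\varepsilon_ne^{\ell T}$. For large $n$ this is less than $1$, so the solution and the bound extend to $[0,T]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} D.~S. Abrams and S.~Lloyd. Nonlinear quantum mechanics implies polynomial-time solution for NP-complete and \#P problems. \emph{Phys. Rev. Lett.} 81, 1998.

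\bibitem{AS} A.~Agrachev and A.~Sarychev. Control in the spaces of ensembles of points. \emph{SIAM J. Control Optim.} 58, 2020.

\bibitem{AM} N.~Anantharaman and F.~Maci\`a. Semiclassical measures for the Schr\"odinger equation on the torus. \emph{J. Eur. Math. Soc.} 16, 2014.

\bibitem{BMS} J.~M. Ball, J.~E. Marsden, and M.~Slemrod. Controllability for distributed bilinear systems. \emph{SIAM J. Control Optim.} 20, 1982.

\bibitem{BCP} K.~Beauchard, R.~Carles, and E.~Pozzoli. Small-time approximate controllability of the logarithmic Schr\"odinger equation. Preprint, 2025.

\bibitem{BL} K.~Beauchard and C.~Laurent. Local controllability of 1D linear and nonlinear Schr\"odinger equations with bilinear control. \emph{J. Math. Pures Appl.} 94, 2010.

\bibitem{BP} K.~Beauchard and E.~Pozzoli. Small-time approximate controllability of bilinear Schr\"odinger equations and diffeomorphisms. Preprint, 2024.

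\bibitem{CMSB} T.~Chambrion, P.~Mason, M.~Sigalotti, and U.~Boscain. Controllability of the discrete-spectrum Schr\"odinger equation driven by an external field. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26, 2009.

\bibitem{CT} T.~Chambrion and L.~Thomann. On the bilinear control of the Gross--Pitaevskii equation. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 37, 2020.

\bibitem{CM} R.~R. Coifman and Y.~Meyer. Remarques sur l'analyse de Fourier \`a fen\^etre. \emph{C. R. Acad. Sci. Paris S\'er. I} 312, 1991.

\bibitem{DN} A.~Duca and V.~Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem{IHY} N.~Imoto, H.~A. Haus, and Y.~Yamamoto. Quantum nondemolition measurement of the photon number via the optical Kerr effect. \emph{Phys. Rev. A} 32, 1985.

\bibitem{Ja} S.~Jaffard. Contr\^ole interne exact des vibrations d'une plaque rectangulaire. \emph{Portugal. Math.} 47, 1990.

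\bibitem{Ko} V.~Komornik. On the exact internal controllability of a Petrowsky system. \emph{J. Math. Pures Appl.} 71, 1992.

\bibitem{LK} J.-S. Li and N.~Khaneja. Control of inhomogeneous quantum ensembles. \emph{Phys. Rev. A} 73, 2006.

\bibitem{LB} S.~Lloyd and S.~L. Braunstein. Quantum computation over continuous variables. \emph{Phys. Rev. Lett.} 82, 1999.

\bibitem{MN} M.~Morancey and V.~Nersesyan. Simultaneous global exact controllability of an arbitrary number of 1D bilinear Schr\"odinger equations. \emph{J. Math. Pures Appl.} 103, 2015.

\bibitem{Mo} J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.

\bibitem{Ne} V.~Nersesyan. Global approximate controllability for Schr\"odinger equation in higher Sobolev norms and applications. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 27, 2010.

\bibitem{Tao} T.~Tao. \emph{Nonlinear Dispersive Equations: Local and Global Analysis}. CBMS Regional Conference Series 106, Amer. Math. Soc., 2006.

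\end{thebibliography}

\end{document}
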